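\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{thme}{Theorem E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}

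\title[Marstrand-type theorems with integer multipliers]{Marstrand-type Theorems with Integer Multipliers and the Hasse Principle for Diagonal Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cK$ be the set of $k$-th powers, $k\geq 3$. Marstrand-type theorems in $\Z^d$ give the size of $\lambda_1\cK+\cdots+\lambda_s\cK$ for almost every real $\lambda$. We prove theorems of this kind for integer multipliers of size at most $A$, at scales which are powers of $A$. For every $s$, the typical sumset is essentially as large as counting allows, and for $s\geq k+2$ it contains almost every integer that it contains locally. For $s\geq k+3$, we show that almost all equations
\[a_1x_1^k+\cdots+a_sx_s^k=0\]
satisfy the Hasse principle. This was previously known for $s\geq 3k+2$, and the new range covers all diagonal Fano hypersurfaces except those in $k+1$ or $k+2$ variables.
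\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fractal dimensions for sets of lattice points were developed by Barlow and Taylor \cite{bt}. Lima and Moreira \cite{lima} proved an analogue of Marstrand's projection theorem for such sets, and Glasscock \cite{glasscock} extended it to $\Z^d$ and to the mass dimension. The main application in both papers is to sums of polynomial values. By Corollary F of \cite{glasscock}, for almost every $\lambda\in\R^s$ the set $\lambda_1f_1(\Z)+\cdots+\lambda_sf_s(\Z)$ has mass dimension $\min(1,\sum_i1/\deg f_i)$, and its integer parts have positive upper density if $\sum_i1/\deg f_i>1$.

In these results the multipliers are real and the sums are rounded. When the multipliers are integers there is no rounding, and membership in the sumset is a Diophantine equation. Lima and Moreira showed by example that their theorem then fails for general sets. Our goal is to prove Marstrand-type theorems with integer multipliers for the $k$-th powers, and to make them precise enough to solve individual equations.

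Fix $k\geq3$ and let $\cK=\{0,1,2^k,3^k,\ldots\}$. For $a\in\Z^s$, the sumset $\Sigma(a)=a_1\cK+\cdots+a_s\cK$ consists of those $n$ for which
\begin{equation}\label{eqn:main}
a_1x_1^k+\cdots+a_sx_s^k=n
\end{equation}
is soluble in non-negative integers. Write $|a|=\max_i|a_i|$. A statement holds for \emph{almost all} $a$ with $|a|\leq A$ if it fails for $o(A^s)$ of them as $A\to\infty$. For a fixed $a$, describing $\Sigma(a)$ at all scales is a form of Waring's problem, so we work at scales $T=A^\theta$.

The first result is the analogue of the dimension formula above.

\begin{thma}
Let $s\geq1$, $1<\theta\leq k+1$, $\eps>0$, and $T=A^\theta$. For almost all $a\in\N^s$ with $|a|\leq A$,
\[T^{-\eps}\leq\frac{\big|\Sigma(a)\cap[0,T]\big|}{\min\big(T,(T/A)^{s/k}\big)}\leq T^{\eps}.\]
\end{thma}

The second replaces positive density by a local--global principle. Say that $n$ is \emph{locally represented} by $a$ if (\ref{eqn:main}) is soluble in non-negative real numbers and in $\Z_p$ for every prime $p$.

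\begin{thmb}
Let $s\geq k+2$, $\frac{s}{s-k}<\theta<s$, and $T=A^\theta$. There are $o(A^sT)$ pairs $(a,n)$ with $|a|\leq A$ and $|n|\leq T$ for which $n$ is locally represented by $a$ but $n\notin\Sigma(a)$.
\end{thmb}

The lower limit on $\theta$ cannot be reduced: below it, $(T/A)^{s/k}=o(T)$, and typical positive multipliers give too few sums.

Theorem B averages over $n$, so it gives no information about the most important target, $n=0$. There the question is whether a random diagonal hypersurface satisfies the Hasse principle, that is, whether it has a rational point as soon as it has points over $\R$ and every $\Q_p$. The usual heuristic predicts points in the Fano range $s\geq k+1$. In the family of all forms of degree $k$, the corresponding conjecture of Poonen and Voloch \cite{pv} was proved by Browning, Le Boudec, and Sawin \cite{bls}, except for cubic surfaces. Diagonal forms have density zero in that family. For them, the closest earlier result is due to Br\"udern and Dietmann.

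\begin{thmc}[\cite{bd2}]
If $s\geq3k+2$, then almost all equations $a_1x_1^k+\cdots+a_sx_s^k=0$ satisfy the Hasse principle.
\end{thmc}

Our main result removes all but two of the remaining cases in the Fano range.

\begin{thmd}
Let $s\geq k+3$ and $\eps>0$. For almost all $a$ with $|a|\leq A$, if
\[a_1x_1^k+\cdots+a_sx_s^k=0\]
has a non-zero solution in $\R$ and in every $\Q_p$, then it has a non-zero solution in $\Z^s$ with $|x|\leq A^{1/(s-k)+\eps}$.
\end{thmd}

The exponent $1/(s-k)$ is the one predicted by the heuristic; the exponent in \cite{bd2} is $1/(s-k-2)$. The same proof treats any prescribed target.

\begin{thme}
Let $s\geq k+3$ and $\theta<s/2$. Uniformly in $|n|\leq A^\theta$, the following holds for almost all $a$ with $|a|\leq A$. If the $a_i$ are not all of the same sign and (\ref{eqn:main}) has a solution in $\Z_p^s\setminus p\Z_p^s$ for every prime $p$, then it has a solution in $\N^s$.
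\end{thme}

We obtain no rate of decay for the exceptional sets. We do not reach $s=k+1$ in Theorem B, or $s=k+1,k+2$ in Theorem D. For inequalities with random \emph{real} coefficients, the range $s>2k$ was treated in \cite{bd1} and the range $s\geq k+1$ by Sun, Wang, and Zhao \cite{swz}.

The difficulty with integer multipliers is that there are too few of them. If the variables have size $X$, then an integer analogue of the transversality used in \cite{lima,glasscock} requires $A\geq X^k$. Solutions are expected only when $X^{s-k}\geq A$, so this approach stops at $s=2k$. We instead prove sharp mean value estimates with $A$ close to $X$ or $X^2$. The variables are products of many primes. Extracting a prime $p$ produces a congruence modulo $p^k$, as in Vinogradov's $p$-adic method and in Vaughan's work on smooth numbers \cite{vaughan}. Our use of fractional moments, and of a weighted tree of applications of H\"older's inequality, follows ideas of Wooley \cite{wooley1,wooley2}. The new point is that the congruence can be absorbed by shortening the range of the multipliers, so that no variable is used up.

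There are two parts to the paper. Section \ref{sec:mean} contains the mean value estimates. Section \ref{sec:theorems} derives Theorems A, B, D, and E from them by a variance argument, as in \cite{bd2,bls}, and ends with some examples.

\section{Mean values with short multipliers}\label{sec:mean}

Besides the prime number theorem in arithmetic progressions and the Brun--Titchmarsh inequality (see \cite{mv}), this section uses only Weyl's inequality.

\subsection{Definitions and basic properties}

Write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\Z$. Fix a real number $\sigma>0$ and integers $J\geq2$ and $W\geq1$. Let $A\to\infty$, and let
\[X\asymp A^{1/\sigma},\qquad P=X^{1/J},\qquad T=A^{1+k/\sigma}\asymp AX^k.\]
Implied constants may depend on all fixed parameters but not on $A$. The notation $F\lessapprox G$ means $F\ll(\log X)^CG$ for some constant $C$.

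For $1\leq j\leq J$, let $\cP_j$ be the set of primes $p\equiv1\pmod W$ with
\[1-\frac j{2J}<\frac pP\leq1-\frac{j-1}{2J}.\]
These sets are disjoint subsets of $(P/2,P]$. For $I\subseteq\{1,\ldots,J\}$, let $\cS_I$ be the set of products of one prime from each $\cP_j$, $j\in I$. Thus $|\cS_I|\asymp(P/\log P)^{|I|}$. Put $\cS=\cS_{\{1,\ldots,J\}}\subseteq[2^{-J}X,X]$. Averages $\E$ over these sets are uniform.

For $B\geq1$, let $K_B(\gamma)=\max(0,1-2B\|\gamma\|)$. This function decreases with $B$ and has integral $1/(2B)$. Its Fourier coefficients
\[\varpi_B(a)=\frac1{2B}\left(\frac{\sin(\pi a/2B)}{\pi a/2B}\right)^2\]
form a probability measure on $\Z$, and $\varpi_B(a)\gg1/B$ for $|a|\leq B$. For integers $1\leq q\leq B$,
\begin{equation}\label{eqn:kernel}
\sum_{b=1}^qK_B(\gamma+b/q)=K_{B/q}(q\gamma),
\end{equation}
since at most one term on the left is non-zero. With $f(\alpha)=\E_{z\in\cS}\,e(\alpha z^k)$, define
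\[\Gamma(\alpha,\beta)=\sum_{a\in\Z}\varpi_A(a)f(a\alpha)\overline{f(a\beta)}=\E_{z,z'\in\cS}K_A(\alpha z^k-\beta z'^k)\]
and $\Phi(\alpha)=\Gamma(\alpha,\alpha)$. By Cauchy--Schwarz,
\begin{equation}\label{eqn:cs}
0\leq\Gamma(\alpha,\beta)\leq\Phi(\alpha)^{1/2}\Phi(\beta)^{1/2}\leq1.
\end{equation}

\begin{theorem}\label{thm:mean}
Let $m$ be real and $\eps>0$, and let $J$ be sufficiently large in terms of $k$, $m$, $\sigma$, and $\eps$.
\begin{enumerate}[i.]
\item If $m\geq k+1$ and $\sigma>k/(m-1)$, then $\int_\T\Phi^m\ll X^\eps(T^{-1}+X^{-m})$.
\item If $m\geq k+2$ and $\sigma>2k/(m-2)$, then $\int_{\T^2}\Gamma^m\ll X^\eps(T^{-2}+X^{-m}T^{-1})$.
\end{enumerate}
\end{theorem}

Both integrals are at least $(2A)^{-m}$, so the conditions on $\sigma$ are sharp up to the endpoint. We prove the two parts together.

\begin{definition}
A \emph{system} is a random vector $y\in\Z^r$ of one of three types, with $z$ and $z'$ independent and uniform:
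\begin{itemize}
\item \emph{single}: $r=1$ and $y=z^k$, where $z\in\cS_I$;
\item \emph{difference}: $r=1$ and $y=z^k-z'^k$, where $z,z'\in\cS_I$;
\item \emph{pair}: $r=2$ and $y=(z^k,z'^k)$, where $z\in\cS_I$ and $z'\in\cS_{I'}$.
\end{itemize}
Its \emph{length} $\ell$ is $|I|$ for the first two types and $|I|+|I'|$ for the third.
\end{definition}

Given a system and $B\geq1$, let $y_1,\ldots,y_r$ be independent copies of $y$. For $\omega\in\T^r$ and an $(r-1)$-dimensional subspace $V\subseteq\Q^r$, set
\begin{gather*}
G(\omega)=\E\,K_B(\omega\cdot y),\qquad G_V(\omega)=\E\,K_B(\omega\cdot y)\one_{y\in V},\\
G^*(\omega)=\E\,\one_{\det(y_1,\ldots,y_r)\neq0}\prod_{i=1}^rK_B(\omega\cdot y_i).
\end{gather*}
Call $\omega$ \emph{degenerate} if $G_V(\omega)>G(\omega)/2$ for some $V$. We have $G^*=G-G_{\{0\}}$ when $r=1$, and $G^*=G^2-\sum_VG_V^2$ when $r=2$. Therefore
\begin{equation}\label{eqn:star}
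G^*\leq rG^{r-1}(G-G_V)\ \text{ for all $V$},\qquad G^*\geq G^r/2\ \text{ at non-degenerate points}.
\end{equation}
Fix a real number $\mu\geq k$, put $\rho=\mu/(\mu+1)$, and define
\[\cM(B)=\int_{\T^r}G^\mu G^*,\qquad\cD_m(B)=\sum_V\int_{\T^r}G_V^m.\]

\begin{lemma}\label{lem:lines}
For a single system $\cD_m=0$, and for a difference system $\cD_m=|\cS_I|^{-m}$. For a pair system,
\[\cD_m(B)\lessapprox\sum_{I_0\subseteq I\cap I'}P^{\ell-2i+m(i-\ell)}\int_\T G_0^m,\]
where $i=|I_0|$ and $G_0$ is the function $G$ of the single system on $\cS_{I_0}$.
\end{lemma}

\begin{proof}
The first two claims are clear. A line $V$ containing a value of $(z^k,z'^k)$ determines the reduced fraction $z/z'=t/t'$. The values on $V$ are then given by $z=gt$ and $z'=gt'$, where $g$ runs over $\cS_{I_0}$ for a set $I_0\subseteq I\cap I'$ determined by $V$. Thus
\[G_V(\omega)=\frac{|\cS_{I_0}|}{|\cS_I||\cS_{I'}|}\,G_0\big(\omega\cdot(t^k,t'^k)\big).\]
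At most $P^{\ell-2i}$ lines correspond to a given $I_0$.
\end{proof}

\subsection{Removing a prime}

A system of positive length can be shortened by deleting an index $j$ from $I$; for a pair system with $I$ empty, first exchange the two coordinates. Quantities attached to the shorter system carry a superscript $-$. Let $D_p$ be multiplication of the first coordinate by $p^k$. Then
\begin{equation}\label{eqn:descend}
G(\omega)\leq\E_{p\in\cP_j}G^-(D_p\omega).
\end{equation}
This is an equality for single and pair systems. For a difference system it follows from Cauchy--Schwarz and the identity $G(\omega)=\sum_a\varpi_B(a)|\E_z\,e(a\omega z^k)|^2$.

The next lemma is the key step. Its main term compares a system with the shorter system, and with the same system for a shorter range of multipliers. The latter carries the small weight $1-\rho$.

\begin{lemma}\label{lem:recursion}
If $\ell\geq1$ and $B\geq P^k$, then
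\[\cM(B)\lessapprox\big(P^{-k}\cM^-(B)\big)^\rho\big(P^{-rk}\cM(B/P^k)\big)^{1-\rho}+P^{-k}\cM^-(B)+B^{-1}\cD^-_{\mu+r-1}(B).\]
\end{lemma}

\begin{proof}
For $p\in\cP_j$, define $G^{*,p}$ in the same way as $G^*$ but with the condition $p\nmid\det(y_1,\ldots,y_r)$. Let $G^{(p)}$ be the part of $G$ coming from vectors $y$ whose first coordinate is not divisible by $p$.

Consider $\omega$ with $G^*(\omega)>0$, and call $p$ \emph{good} for $\omega$ if $G^{*,p}\geq G^*/2$ there. A non-zero determinant has size at most $X^{2k}$, and so has $O(1)$ prime factors in $\cP_j$. Hence $\sum_p(G^*-G^{*,p})\ll G^*$, and all but $O(1)$ primes are good. If $p$ does not divide the determinant, then it does not divide the first coordinate of some $y_i$, so $G^{*,p}\leq rG^{r-1}G^{(p)}$. Thus, for good $p$,
\begin{equation}\label{eqn:good}
G^{*,p}\gg G^*\qquad\text{and}\qquad G^{(p)}\gg G^*/G^{r-1}.
\end{equation}

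Divide $\cP_j$ into three classes, depending on $\omega$. The first consists of those $p$ for which $D_p\omega$ is degenerate for the shorter system. Of the remaining primes, those that are not good form the second class, and those that are good form the third. One class contributes at least $G(\omega)/3$ to the right side of (\ref{eqn:descend}), and we split the integral $\cM(B)$ into three parts accordingly. Put $F=(G^-)^\mu(G^-)^*$, so that $\int F=\cM^-(B)$. By (\ref{eqn:star}), primes in the last two classes satisfy
\begin{equation}\label{eqn:F}
G^-(D_p\omega)^{\mu+r}\leq2F(D_p\omega).
\end{equation}

\emph{First class.} Each $p$ in this class has a $V$ with $G^-(D_p\omega)\leq2G_V^-(D_p\omega)$. Apply Jensen's inequality to the power $G^{\mu+r-1}$, and apply (\ref{eqn:star}) with the subspace $D_pV$. This gives
\[G^\mu G^*\ll\E_p\sum_V(G-G_{D_pV})(\omega)\;G_V^-(D_p\omega)^{\mu+r-1}.\]
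The first factor on the right is an average of the functions $K_B(\omega\cdot y)\one_{y\notin D_pV}$. If $r=1$, the second factor is constant. If $r=2$, it is a function of $\omega\cdot y_0$ for a non-zero integer vector $y_0\in D_pV$, and $(\omega\cdot y,\omega\cdot y_0)$ is uniformly distributed on $\T^2$ when $y\notin D_pV$. In both cases the integral is $O(B^{-1}\cD^-_{\mu+r-1}(B))$.

\emph{Second class.} This class has $O(1)$ members, so one of them satisfies $G(\omega)\ll|\cP_j|^{-1}G^-(D_p\omega)$. By (\ref{eqn:F}),
\[G^\mu G^*\leq G^{\mu+r}\ll|\cP_j|^{-\mu-r}\sum_pF(D_p\omega).\]
The integral is $O(|\cP_j|^{1-\mu-r}\cM^-(B))$, which is $\lessapprox P^{-k}\cM^-(B)$ because $\mu\geq k$.

\emph{Third class.} Let $H_p(\omega)$ and $H_p^*(\omega)$ be the values at $p^k\omega$ of $G$ and $G^*$ formed with $B/P^k$ in place of $B$. These functions are invariant under translation by $p^{-k}\Z^r$, and $H_p\geq G$. We claim that on this part of the integral,
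\begin{equation}\label{eqn:holder}
G^\mu G^*\ll\E_p\left(\frac{G^{(p)}}{H_p}F(D_p\omega)\right)^\rho\Big(G^{*,p}H_p^\mu\Big)^{1-\rho}.
\end{equation}
Indeed, the powers of $H_p$ cancel because $\mu(1-\rho)=\rho$. Keep only the primes in the third class, and use (\ref{eqn:good}), (\ref{eqn:F}), and Jensen's inequality with the exponent $(\mu+r)\rho\geq1$. The right side is then
\[\gg G^*\,G^{-(r-1)\rho}\,G^{(\mu+r)\rho}=G^*G^\mu.\]

It remains to integrate the two factors in (\ref{eqn:holder}), with $0/0$ read as $0$. By (\ref{eqn:kernel}), the average of $G^{(p)}$ over translations of the first coordinate of $\omega$ by multiples of $p^{-k}$ is at most $p^{-k}H_p$. These translations do not change $H_p$ or $F(D_p\omega)$, so
\[\int\frac{G^{(p)}}{H_p}F(D_p\omega)\,d\omega\leq p^{-k}\cM^-(B).\]
If $p\nmid\det(y_1,\ldots,y_r)$, then $b\mapsto(b\cdot y_1,\ldots,b\cdot y_r)$ permutes $(\Z/p^k\Z)^r$. By (\ref{eqn:kernel}) again, the average of $G^{*,p}$ over translations by $p^{-k}\Z^r$ is at most $p^{-rk}H_p^*$, so
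\[\int G^{*,p}H_p^\mu\leq p^{-rk}\int H_p^*H_p^\mu=p^{-rk}\cM(B/P^k).\]
H\"older's inequality in $(p,\omega)$ now gives the first term in the lemma.
\end{proof}

\subsection{The iteration}

Repeated use of Lemma \ref{lem:recursion} behaves like a random walk. With probability $\rho$ a prime is removed, and with probability $1-\rho$ the parameter $B$ is divided by $P^k$. On average, removing a prime divides $B$ by only $P^{k/\mu}$. If $B$ starts with enough in reserve, the primes are very likely to run out first.

\begin{prop}\label{prop:walk}
Let $\tau>1/\mu$. There are $\zeta>1$ and $C>0$, depending only on $k$, $\mu$, and $\tau$, with the following property. For a system of length $\ell$ and $1\leq B\leq A$, put
\[v=\frac{\log B}{k\log P}-\tau\ell,\qquad\Delta=B^rP^{k\ell}\cM(B).\]
Then $\Delta\lessapprox P^{CJ\zeta^{-v}}$ for single systems, and $\Delta\lessapprox P^{k+CJ\zeta^{-v}}$ for the other two types.
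\end{prop}

\begin{proof}
The function $\rho\zeta^{-\tau}+(1-\rho)\zeta$ equals $1$ at $\zeta=1$, where its derivative is $1-\rho-\rho\tau<0$. Fix $\zeta>1$ with
\begin{equation}\label{eqn:zeta}
\rho\zeta^{-\tau}+(1-\rho)\zeta\leq1.
\end{equation}
If $v\leq1$, then $\cM\leq1$ and $\ell\leq2J$ give $\Delta\leq P^{2k(1+2\tau J)+2kJ}$, which suffices when $C$ is large. If $\ell=0$, then $\cM(B)\leq1/B$ for a single system and $\cM(B)=0$ for the other types.

In the remaining cases $B\geq P^k$, and Lemma \ref{lem:recursion} gives
\[\Delta\lessapprox(\Delta^-)^\rho\,\widetilde\Delta^{1-\rho}+\Delta^-+B^{r-1}P^{k\ell}\cD^-_{\mu+r-1}(B).\]
Here $\Delta^-$ belongs to the shorter system, for which $v$ becomes $v+\tau$, and $\widetilde\Delta$ belongs to the same system with $B/P^k$, for which $v$ becomes $v-1$. We induct on $\ell$ and, for fixed $\ell$, on $\lceil v\rceil$. The depth of the induction is bounded because $B\leq A$. By (\ref{eqn:zeta}), the first two terms obey the required bound.

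The last term is estimated by Lemma \ref{lem:lines}. For single systems it vanishes, which completes that case. For difference systems it is $\lessapprox P^{k\ell-\mu(\ell-1)}\leq P^k$. For pair systems, apply the single case to $\int G_0^{\mu+1}$, noting that the value of $v$ for a single system of length $i\leq\ell-1$ is at least the present one. The term belonging to $I_0$ is then $\lessapprox P^{CJ\zeta^{-v}}$ times $P$ to the power
\[k\ell+(\ell-1-2i)+(\mu+1)(i-\ell+1)-ki=k-(\mu-k)(\ell-1-i)-i\leq k.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
With $B=A$, the functions $\Phi$ and $\Gamma(\alpha,-\beta)$ are the functions $G$ of the difference and pair systems of length $rJ$. Take $\mu=m-r\geq k$, and choose $\tau$ with $1/\mu<\tau<\sigma/(rk)$. For systems of length at most $rJ$ we have $v\geq J(\sigma/k-r\tau)-o(1)$, so $CJ\zeta^{-v}\leq1$ when $J$ is large. Proposition \ref{prop:walk} gives $\cM(A)\lessapprox P^{k+1}T^{-r}$. By (\ref{eqn:star}),
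\[\int G^m\ll\cM(A)+\cD_m(A).\]
If $r=1$, then $\cD_m(A)\lessapprox X^{-m}$. If $r=2$, then Lemma \ref{lem:lines}, the inequality $G_0^m\leq G_0^{\mu+1}$, and Proposition \ref{prop:walk} give
\[\cD_m(A)\lessapprox\max_{0\leq i\leq J}P^{2J-2i+m(i-2J)}\frac P{AP^{ki}}\ll PX^{-m}T^{-1},\]
since the exponent is non-decreasing in $i$ when $m\geq k+2$. Finally, take $J>(k+1)/\eps$.
\end{proof}

\subsection{Large values}

To remove the factor $X^\eps$, we need to know where $\Phi$ is large. For $Q\geq1$, let $\fM(Q)$ be the set of $\alpha\in\T$ within $Q/T$ of a fraction with denominator at most $Q$. We use Weyl's inequality in the following form \cite[Theorem 5.1]{baker}: for each $c'>0$ there is a $c>0$ such that, for large $X$,
\begin{equation}\label{eqn:weyl}
\Big|\sum_{x\leq X}e(\gamma x^k)\Big|\geq X^{1-2c}\quad\Longrightarrow\quad\|q\gamma\|\leq X^{c'-k}\ \text{ for some }1\leq q\leq X^{c'}.
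\end{equation}

\begin{lemma}\label{lem:large}
There is a $c>0$, depending only on $k$ and $\sigma$, such that for $1\leq H\leq X^c$ the set $\{\Phi\geq1/H\}$ has measure $O(H^{(k+2)/2}/T)$ and lies in $\fM(O(H^k))$.
\end{lemma}

\begin{proof}
Let $c_1=\min(\sigma,1)/2$, $c'=c_1/20$, and $N=\lfloor X^{c_1}\rfloor$. Choose $c\leq c'/2$ as in (\ref{eqn:weyl}), and suppose that $\Phi(\alpha)\geq1/H$.

We first find a rational approximation to $\alpha$. At least $X^{2-2c}$ pairs of positive integers $x,x'\leq X$ satisfy $\|\alpha(x^k-x'^k)\|\leq1/(2A)\leq1/(2N)$. By positivity of the Fej\'er kernel,
\[\sum_{|a|<N}\Big(1-\frac{|a|}N\Big)\Big|\sum_{x\leq X}e(a\alpha x^k)\Big|^2\gg NX^{2-2c}.\]
So (\ref{eqn:weyl}) applies to $\gamma=a\alpha$ for $\gg NX^{-2c}$ integers $1\leq a<N$, and $\gg NX^{-2c'}$ of these share the same denominator $q_0$. Two of them differ by some $h\ll X^{2c'}$, and the largest of them is some $a_0\gg NX^{-2c'}$. Write $q_0h\alpha=b_0+\gamma_0$ with $b_0\in\Z$ and $|\gamma_0|\leq2X^{c'-k}$. Since $|a_0\gamma_0|<1/2$,
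\[|a_0\gamma_0|=\|hq_0a_0\alpha\|\ll X^{3c'-k},\]
so $\gamma_0=o(X^{-k})$. Therefore $\alpha=b/q+\beta$, where $(b,q)=1$, $q\ll X^{3c'}$, and $q|\beta|X^k=o(1)$.

It follows that a pair $z,z'\in\cS$ can contribute to $\Phi(\alpha)$ only if $q\mid z^k-z'^k$ and $|\beta(z^k-z'^k)|\leq1/(2A)$. The second condition gives $|z-z'|\ll X/\Lambda$, where $\Lambda=\min(1+T|\beta|,X^{1/2})$. Let $g=(z,q)$, which takes $O(1)$ values, and let $q'=q/(q,g^k)$. Since $z$ is squarefree, we have $z=gt$ and $z'=gt'$ with $(t,q)=1$ and $q'\mid t^k-t'^k$. Given $t$, the integer $t'$ lies in $O(q'^\eps)$ residue classes modulo $q'$ and in an interval of length $O(X/(g\Lambda))$. Counting all such integers shows that, for some $g$,
\[\frac1H\leq\Phi(\alpha)\lessapprox\frac{q'^\eps}{g^2q'\Lambda}.\]
In particular $\Lambda=1+T|\beta|$. If $H\geq P^{1/10}$, the logarithms can be absorbed, and
\begin{equation}\label{eqn:gq}
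g^2q'\Lambda\ll H^{1+3\eps}.
\end{equation}
If $H<P^{1/10}$, then $g=1$ and $q\Lambda\leq P^{1/4}$. In this case, fix $z$ and all but one prime factor of $z'$. The remaining prime lies in $O(q^\eps)$ classes modulo $q$ and in an interval of length $O(P/\Lambda)$. The Brun--Titchmarsh inequality gives $\Phi(\alpha)\ll q^{2\eps-1}\Lambda^{-1}$, and (\ref{eqn:gq}) holds again.

Since $q\mid g^kq'$, (\ref{eqn:gq}) places $\alpha$ in $\fM(O(H^k))$. Writing $H_1$ for a large constant multiple of $H^{1+3\eps}$, the measure of all such $\alpha$ is
\[\ll\sum_{g^2q'\leq H_1}g^kq'\,\frac{H_1}{g^2q'T}\ll\frac{H_1^2}T\sum_{g\leq\sqrt{H_1}}g^{k-4}\ll\frac{H^{(k+2)/2}}T\]
when $\eps$ is small.
\end{proof}

Let $\chi_Q$ equal $1/Q$ on $\fM(Q)$ and $1$ elsewhere.

\begin{prop}\label{prop:minor}
Let $r\in\{1,2\}$, $s\geq k+r+1$, and $rk/(s-r)<\sigma<s-k$, and let $J$ be large in terms of $k$, $s$, and $\sigma$. For each $Q\geq1$ and all $A$ large in terms of $Q$,
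\begin{align*}
\int_\T\chi_Q\Phi^s&\ll Q^{-1/(2k)}T^{-1}&&\text{if }r=1,\\
\int_{\T^2}\chi_Q(\alpha)\chi_Q(\beta)\Gamma(\alpha,\beta)^s&\ll Q^{-1/k}T^{-2}&&\text{if }r=2,
\end{align*}
with implied constants independent of $Q$.
\end{prop}

\begin{proof}
Let $c$ be as in Lemma \ref{lem:large}. Summing that lemma over dyadic values of $H$ gives, for $t\geq(k+3)/2$,
\begin{equation}\label{eqn:major}
\int_{\Phi\geq X^{-c}}\chi_Q\Phi^t\ll\frac1T\Big(\frac1Q+\sum_{H\gg Q^{1/k}}H^{-1/2}\Big)\ll\frac{Q^{-1/(2k)}}T.
\end{equation}
Choose $m\in[k+r,s)$ with $rk/(m-r)<\sigma<m-k$, so that $X^{-m}\ll T^{-1}$. Since $c$ does not depend on $J$, we may apply Theorem \ref{thm:mean} with $\eps=c(s-m)/4$.

For $r=1$, use (\ref{eqn:major}) with $t=s$. The set where $\Phi<X^{-c}$ contributes at most $X^{-c(s-m)}\int\Phi^m=o(T^{-1})$. For $r=2$, use (\ref{eqn:cs}) and (\ref{eqn:major}) with $t=s/2$ on the set where $\Phi(\alpha),\Phi(\beta)\geq X^{-c}$. Elsewhere $\Gamma\leq X^{-c/2}$, and the contribution is at most $X^{-c(s-m)/2}\int\Gamma^m=o(T^{-2})$.
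\end{proof}

\section{Marstrand-type theorems and applications}\label{sec:theorems}

In this section $T=A^\theta$, $\sigma=k/(\theta-1)$, and $Y=(T/A)^{1/k}=A^{1/\sigma}$. For $a\in\Z^s$ and $d\in\N^s$, let $\nu_{a,d}$ be the distribution of
\[a_1(d_1z_1)^k+\cdots+a_s(d_sz_s)^k,\]
where the $z_i$ are independent and uniform in $\cS$. Write $\E_a$ for the average over $a\in\Z^s$ with weights $\prod_i\varpi_A(a_i)$. A non-negative sum over $|a|\leq A$ is $O(A^s)$ times this average. With $\widehat\nu(\alpha)=\sum_n\nu(n)e(n\alpha)$, we have
\begin{equation}\label{eqn:average}
\E_a\,\widehat\nu_{a,d}(\alpha)\overline{\widehat\nu_{a,d}(\beta)}=\prod_{i=1}^s\Gamma(d_i^k\alpha,d_i^k\beta)\leq\sum_{i=1}^s\Gamma(d_i^k\alpha,d_i^k\beta)^s.
\end{equation}

\subsection{The size of the sumset}

As in \cite{lima,glasscock}, a bound for the average energy gives a lower bound for the sumset.

\begin{proof}[Proof of Theorem A]
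The upper bound follows by counting the possible $x_i$, since almost all $a$ have $\min_ia_i\geq A/\log A$. For the lower bound we may decrease $\theta$ slightly and assume $\theta<k+1$, so that $\sigma>1$. Take $W=1$, $X=s^{-1/k}Y$, and $d=(1,\ldots,1)$. Then
\[\E_a\|\nu_{a,d}\|_2^2=\int\Phi^s\ll X^{\eps/3}(T^{-1}+X^{-s}).\]
For $s\geq k+1$ this is part i. of Theorem \ref{thm:mean}. For $s\leq k$ it follows by H\"older's inequality from the case $m=k+1$, because $T\gg X^{k+1}$. By Markov's inequality, almost all $a$ satisfy $\|\nu_{a,d}\|_2^2\leq X^{\eps/2}(T^{-1}+X^{-s})$. If $a\in\N^s$ and $|a|\leq A$, the support of $\nu_{a,d}$ lies in $\Sigma(a)\cap[0,T]$. By Cauchy--Schwarz, it has at least $\|\nu_{a,d}\|_2^{-2}$ elements.
\end{proof}

\subsection{Regular equations}

For the remaining theorems we compare $\nu_{a,d}$ with a smoothed version which depends only on local information. Here $s\geq5$. Let $w$ be large in terms of $k$ and $s$, let $E\in\N$, and let $v_p$ be the $p$-adic valuation.

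\begin{definition}\label{def:regular}
A pair $(a,n)\in\Z^s\times\Z$ is \emph{$(w,E)$-regular} if
\begin{enumerate}[i.]
\item $A/E\leq|a_i|\leq A$ for all $i$, and (\ref{eqn:main}) has a real solution in $[Y/E,EY]^s$;
\item for each $p\leq w$, (\ref{eqn:main}) has a solution in $\Z_p^s$ with $v_p(a_jx_j^k)\leq E$ for some $j$;
\item no prime $p>w$ divides two of the $a_i$, and $\sum_{p>w,\ p\mid a_1\cdots a_s}1/p\leq1$.
\end{enumerate}
\end{definition}

Put $L=E+k+2$ and $W=\prod_{p\leq w}p^L$. For a large integer $Q$, let $M=W^2\,Q!$ and $h=\lfloor T/(Q^2M)\rfloor$, and let $\kappa$ be the uniform measure on $\{0,M,\ldots,(h-1)M\}$. Every denominator of size at most $Q$ divides $M$, and $hM\leq T/Q^2$. Hence
\begin{equation}\label{eqn:kappa}
|1-\widehat\kappa(\alpha)|\ll\chi_Q(\alpha).
\end{equation}

\begin{lemma}\label{lem:local}
There are $\eta,c_0>0$ and $d_0\in\N$, depending only on $k$, $s$, $J$, $w$, and $E$, with the following property. Let $X=\eta Y$, let $Q$ be large, and let $A$ be large in terms of $Q$. For every $(w,E)$-regular pair $(a,n)$ there is a $d\in\N^s$ with $|d|\leq d_0$ and
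\[(\nu_{a,d}*\kappa)(n)\geq c_0/T.\]
\end{lemma}

\begin{proof}
Let $U$ be the group of units modulo $M$ which are congruent to $1$ modulo $W$, and let $z$ be uniform in $\cS$. By the prime number theorem in progressions, $(z/X,\ z\bmod M)$ converges in distribution to a pair of independent variables. The second is uniform on $U$. The first is a product of $J$ independent uniform variables, so it has a continuous density which is positive on an open interval $\Xi$. This density does not depend on $M$.

\emph{Choice of $d$.} Every residue class modulo $W^2$ is a divisor of $W^2$ times a unit. By the prime number theorem in progressions, if $\eta$ is small we can therefore choose $d_1,\ldots,d_s$ with the following properties:
\begin{itemize}
\item $d_i=g_ip_i$, where $g_i\mid W^2$ and the $p_i>w$ are distinct primes;
\item for each $p\leq w$, $d$ is congruent modulo $p^{2L}$ to the solution in ii.;
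\item if $x$ is the real solution in i., each $\xi_i^0=x_i/(d_iX)$ lies in the middle third of $\Xi$.
\end{itemize}
The last property bounds $|d|$.

\emph{Congruences.} We claim that, for $u_1,\ldots,u_s$ independent and uniform in $U$,
\begin{equation}\label{eqn:cong}
\Pr\Big(\sum_ia_id_i^ku_i^k\equiv n\pmod M\Big)\gg\frac1M,
\end{equation}
uniformly in $Q$. The probability is a product over the prime powers $p^e\,\|\,M$.

Suppose $p\leq w$, and let $j$ be as in ii. With probability $p^{-L(s-1)}$, we have $u_i\equiv1\pmod{p^{2L}}$ for all $i\neq j$. In that case
\[\frac{n-\sum_{i\neq j}a_id_i^ku_i^k}{a_jd_j^k}\in1+p^{2L-E}\Z_p\subseteq1+p^{L+v_p(k)}\Z_p=(1+p^L\Z_p)^k,\]
so at least one value of $u_j$ solves the congruence. The factor at $p$ is thus at least $p^{-Ls}p^{-e}$.

Suppose $p>w$, and let $t_p\leq2$ be the number of $i$ with $p\mid a_id_i$. The Gauss sum bound $|\sum_{u\bmod p}e(bu^k/p)|\leq(k-1)\sqrt p$, valid for $p\nmid b$, evaluates the probability modulo $p$. Since $p\nmid k$, Hensel's lemma then shows that the factor at $p$ is
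\begin{equation}\label{eqn:gauss}
p^{-e}\big(1+O_{k,s}(p^{1-(s-t_p)/2})\big).
\end{equation}
As $s\geq5$ and $w$ is large, the bracket is at least $1/2$. Its error term is $O(p^{-3/2})$ if $t_p=0$ and $O(1/p)$ if $t_p=1$, and the case $t_p=2$ occurs only among the $p_i$. Condition iii. now gives (\ref{eqn:cong}).

\emph{The real place.} Let $R(\xi)=\sum_ia_i(d_iX\xi_i)^k$. Then $R(\xi^0)=n$, and each partial derivative of $R$ has size $\asymp T$ on $\Xi^s$. Hence there is a $\gamma>0$, independent of $Q$, such that whenever $|\xi_i-\xi_i^0|\leq\gamma$ for all $i\geq2$, the condition $0\leq n-R(\xi)<hM$ holds for $\xi_1$ in an interval of length $\gg Q^{-2}$. We may take all of these $\xi_i$ to lie in a fixed compact subinterval of $\Xi$.

Convergence in distribution to a continuous law is uniform over intervals. Summing over the residues counted in (\ref{eqn:cong}), we obtain for large $A$
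\[(\nu_{a,d}*\kappa)(n)=\frac1h\Pr\big(n-R(z/X)\in\{0,M,\ldots,(h-1)M\}\big)\gg\frac1{hQ^2M}\gg\frac1T,\]
where now $z=(z_1,\ldots,z_s)$.
\end{proof}

\subsection{Local--global principles}

Call a $(w,E)$-regular pair \emph{exceptional} if (\ref{eqn:main}) has no solution in $\N^s$ with $|x|\leq Y\log A$.

\begin{prop}\label{prop:exceptional}
Fix $w$ and $E$.
\begin{enumerate}[i.]
\item If $s\geq k+2$ and $s/(s-k)<\theta<s$, there are $o(A^sT)$ exceptional pairs.
\item If $s\geq k+3$ and $s/(s-k)<\theta<s/2$, then, uniformly in $n$, there are $o(A^s)$ vectors $a$ for which $(a,n)$ is exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
The hypotheses are those of Proposition \ref{prop:minor} with $r=1$ and $r=2$, respectively. Fix $J$ as in that proposition, and then $X$ as in Lemma \ref{lem:local}. Put $\delta_{a,d}=\nu_{a,d}-\nu_{a,d}*\kappa$. If $(a,n)$ is exceptional and $A$ is large, then $\nu_{a,d}(n)=0$ whenever $|d|\leq d_0$. By Lemma \ref{lem:local},
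\begin{equation}\label{eqn:deviation}
|\delta_{a,d}(n)|\geq c_0/T\quad\text{for some $d$ with $|d|\leq d_0$}.
\end{equation}

Note that $\chi_Q(\alpha)\leq\chi_{Q/d_i^k}(d_i^k\alpha)$ for $Q\geq d_0^k$, and that multiplication by $d_i^k$ preserves the measure on $\T$. By (\ref{eqn:average}), (\ref{eqn:kappa}), and Proposition \ref{prop:minor}, in case i. we have
\[\E_a\sum_n|\delta_{a,d}(n)|^2\ll\sum_{i=1}^s\int_\T\chi_Q(\alpha)\Phi(d_i^k\alpha)^s\,d\alpha\ll Q^{-1/(2k)}T^{-1}.\]
In case ii., Fourier inversion gives, for every $n$,
\[\E_a|\delta_{a,d}(n)|^2\ll\sum_{i=1}^s\int_{\T^2}\chi_Q(\alpha)\chi_Q(\beta)\Gamma(d_i^k\alpha,d_i^k\beta)^s\,d\alpha\,d\beta\ll Q^{-1/k}T^{-2}.\]
Sum over $|d|\leq d_0$ and use (\ref{eqn:deviation}). For large $A$, the two quantities in the proposition are $O(Q^{-1/(2k)}A^sT)$ and $O(Q^{-1/k}A^s)$. The implied constants do not depend on $Q$, and $Q$ is arbitrary.
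\end{proof}

It remains to check that most locally soluble equations are regular. Fix a small $\eps_0>0$. At most $2A/p$ non-zero integers of size at most $A$ are divisible by $p$, and $\sum_{p>w}p^{-2}\ll1/w$. So, when $w$ is large, all but $O(\eps_0A^s)$ vectors $a$ with $|a|\leq A$ satisfy
\begin{equation}\label{eqn:typical}
\min_i|a_i|\geq\eps_0A\quad\text{and condition iii. of Definition \ref{def:regular}}.
\end{equation}

\begin{proof}[Proof of Theorem B]
Take $E$ large in terms of $\eps_0$. After discarding $O(\eps_0A^sT)$ pairs, we may assume (\ref{eqn:typical}), that $|n|\geq\eps_0T$, and that $v_p(n)\leq E$ for all $p\leq w$. Suppose that $n$ is locally represented. In any $p$-adic solution, some term has valuation at most $v_p(n)$, which gives condition ii. Some $a_j$ has the sign of $n$. Setting every other variable equal to a small fixed multiple of $Y$ and solving for $x_j$ gives condition i. So $(a,n)$ is regular. Apply part i. of Proposition \ref{prop:exceptional}, and let $\eps_0\to0$.
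\end{proof}

\begin{proof}[Proof of Theorems D and E]
For Theorem E, we may increase $\theta$ and assume that $s/(s-k)<\theta<s/2$. Take $E$ large in terms of $\eps_0$. After discarding $O(\eps_0A^s)$ vectors, we may assume (\ref{eqn:typical}) and that $v_p(a_i)\leq E$ for all $i$ and all $p\leq w$. A solution in $\Z_p^s\setminus p\Z_p^s$ then satisfies condition ii.

Choose $i$ and $j$ with $a_i>0>a_j$. Let $x_j$ be a large fixed multiple of $Y$, let the variables other than $x_i$ and $x_j$ equal $Y$, and solve for $x_i$. Since $|n|\leq T$, this gives condition i. So $(a,n)$ is regular. Part ii. of Proposition \ref{prop:exceptional}, with $\eps_0\to0$, proves Theorem E, and it gives a solution with $|x|\leq A^{(\theta-1)/k}\log A$.

For Theorem D, take $n=0$ and $\theta$ close to $s/(s-k)$, so that $(\theta-1)/k<1/(s-k)+\eps$. We may assume that no $a_i$ vanishes. A non-zero solution in $\Q_p^s$ can be scaled to lie in $\Z_p^s\setminus p\Z_p^s$. If $k$ is even, real solubility forces the $a_i$ to have mixed signs. If $k$ is odd, we can arrange this by changing the signs of $a_1$ and $x_1$, which at most doubles the number of exceptions.
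\end{proof}

\subsection{Applications}

\begin{examples}\leavevmode
\begin{enumerate}[i.]
\item The Hasse principle holds for almost all diagonal cubic equations in $6$ variables, quartic equations in $7$ variables, and equations of degree $10$ in $13$ variables. Theorem C requires $11$, $14$, and $32$ variables, respectively.
\item For $s\geq k+3$, a positive proportion of diagonal equations of degree $k$ in $s$ variables have a non-zero integer solution. Indeed, suppose that $a_1>0>a_2$, that $a_1\equiv-a_2\equiv1$ modulo $\prod_{p\leq w}p^{k+2}$, and that condition iii. of Definition \ref{def:regular} holds. For large $w$, a positive proportion of $a$ have these properties. Such an equation is soluble at $p\leq w$ because $-a_1/a_2$ is a $k$-th power in $\Z_p$, and at $p>w$ by the computation leading to (\ref{eqn:gauss}). Now apply Theorem D.
\item By Theorem E, for $s\geq k+3$, almost every diagonal form with coefficients of mixed sign which represents $1$ in every $\Z_p$ also represents $1$ in positive integers.
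\end{enumerate}
\end{examples}

\end{document}
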